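\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{mainTheorem}{Theorem}
\renewcommand{\themainTheorem}{\Alph{mainTheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}

\title[Trivial centralizers in finite regularity]{Trivial centralizers for generic and for almost every diffeomorphism of finite regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Smale's conjecture on centralizers in the $C^{r}$ topology for every non-integer $r>1$ and every closed connected manifold of dimension at least two: a generic $C^{r}$ diffeomorphism commutes only with its iterates. Among diffeomorphisms with a dominated splitting, this holds on an open and dense set. For integer $r\geq2$ we prove the conjecture on manifolds with non-zero Euler characteristic. We also show, for every finite $r>1$ and with no condition on the Euler characteristic, that almost every $C^{r}$ diffeomorphism, in the sense of prevalence, has trivial centralizer.
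\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected smooth manifold. The centralizer $Z^{r}(f)$ of $f\in\Diff^{r}(M)$ is the group of $C^{r}$ diffeomorphisms that commute with $f$. It is called \emph{trivial} if it equals the group $\langle f\rangle$ of iterates of $f$. Smale asked whether the diffeomorphisms with trivial centralizer are dense, whether they are generic, and whether they contain an open and dense set \cite{Smale1,Smale2}. The statement that they are generic is known as Smale's conjecture. On the circle, Kopell answered all three questions positively for $r\geq2$ \cite{Kopell}. For $r=1$, Bonatti, Crovisier and Wilkinson proved the conjecture on every manifold \cite{BCW}, while the third question has a negative answer \cite{BCVW}. For $r>1$ and $\dim M\geq 2$ the published results concern special classes of maps, mostly with some hyperbolicity. These include Axiom A and Anosov diffeomorphisms (Palis and Yoccoz \cite{PY1,PY2}, Fisher \cite{Fisher}), hyperbolic basic sets (Rocha and Varandas \cite{RV}), and certain partially hyperbolic diffeomorphisms (Burslem \cite{Burslem}).

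The conjecture is also the background for the centralizer rigidity program of Damjanovi\'c, Wilkinson, Wu and Xu \cite{DWWX}. For instance, Sandfeldt \cite{Sandfeldt} shows that a smooth conservative perturbation of an irreducible ergodic automorphism of $\mathbb{T}^{4}$ either has virtually trivial centralizer or is smoothly conjugate to the automorphism. The first alternative is expected to be the typical one because of Smale's conjecture. In this paper we study the conjecture itself, in finite regularity and with no assumption on the dynamics.

Throughout, $\dim M\geq2$. If $r$ is not an integer then $C^{r}$ is the usual H\"older class, with the topology of the H\"older norm.

\begin{mainTheorem}\label{Thm:A}
Let $1<r<\infty$. Assume that $r$ is not an integer, or that $M$ has non-zero Euler characteristic. Then the diffeomorphisms with trivial centralizer contain a dense $G_{\delta}$ subset of $\Diff^{r}(M)$.
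\end{mainTheorem}

Our second result says that trivial centralizers are also typical in the sense of measure. Embed $M$ in some $\R^{N}$, let $U$ be a thin tubular neighbourhood of $M$, and let $\Pi:U\to M$ be the nearest point projection.

\begin{mainTheorem}\label{Thm:B}
Let $1<r<\infty$. There is a compactly supported Borel probability measure $\mu$ on $C^{r}(M,\R^{N})$, supported in any prescribed neighbourhood of $0$, with the following property. For every $u\in C^{r}(M,\R^{N})$ and $\mu$-almost every $V$, if $u+V$ takes values in $U$ and $f=\Pi\circ(u+V)$ is a diffeomorphism, then $Z^{r}(f)=\langle f\rangle$.
\end{mainTheorem}

In other words, having trivial centralizer is a prevalent property \cite{HSY,Kaloshin}. One fixed random perturbation almost surely destroys the symmetries of any given diffeomorphism. In particular, trivial centralizers are dense.

\begin{remark}
We do not settle the whole conjecture. The case $r=\infty$ remains open. So does genericity for integer $r\geq2$ when the Euler characteristic vanishes, although Theorem \ref{Thm:Integer} shows how it would have to fail. We also do not treat the volume preserving and symplectic categories. No version of Theorem \ref{Thm:B} should be expected for $r=\infty$, since KAM theory makes smooth perturbations of translations smoothly linearizable for sets of parameters of positive measure \cite{Herman}.
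\end{remark}

\subsection{Main results}

Theorem \ref{Thm:A} follows from two more precise statements. We call a diffeomorphism $f$ \emph{non-degenerate} if at least one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $f$ has at most countably many periodic points,
\item there are no $p\in M$ and $n\geq1$ with $f^{n}p=p$ and $D_{p}f^{n}={\rm id}$.
\end{enumerate}

\begin{theorem}\label{Thm:Open}
Let $r>1$ be a non-integer. There is an open and dense set $\mathcal{O}\subset\Diff^{r}(M)$ such that every non-degenerate $f\in\mathcal{O}$ has trivial centralizer.
\end{theorem}

A dominated splitting of $TM$ into two non-zero bundles persists under perturbation and implies (b). So for these maps we obtain a positive answer to Smale's third question.

\begin{theorem}\label{Thm:Dominated}
Let $r>1$ be a non-integer. Among the $C^{r}$ diffeomorphisms with a dominated splitting, those with trivial centralizer contain an open and dense set.
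\end{theorem}

This applies to all partially hyperbolic diffeomorphisms, and so to a $C^{1}$ neighbourhood of any ergodic toral automorphism. Theorem \ref{Thm:Open} uses that smooth maps are not dense in a H\"older class. For integer $r$ we have a dichotomy.

\begin{theorem}\label{Thm:Integer}
Let $r\geq2$ be an integer. For a generic $f\in\Diff^{r}(M)$,
\begin{enumerate}[label=(\roman*)]
\item either $Z^{r}(f)=\langle f\rangle$,
\item or $f^{n_{i}}\to{\rm id}$ in the $C^{1}$ topology for some sequence of non-zero integers $n_{i}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{Thm:A}]
A generic diffeomorphism is non-degenerate by Lemma \ref{L:Sard}, so for non-integer $r$ we can apply Theorem \ref{Thm:Open}. Let $r$ be an integer and let $M$ have non-zero Euler characteristic. By Fuller's theorem \cite{Fuller}, every homeomorphism of $M$ has a periodic point. By the Kupka--Smale theorem, all periodic points of a generic $f$ are hyperbolic. A hyperbolic periodic point excludes (ii) in Theorem \ref{Thm:Integer}.
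\end{proof}

\subsubsection{Strategy of proofs}

As in \cite{BCW}, we work with compact families of candidates $g$ and show that a commuting $g$ moves points a bounded time along their own orbits. The obstruction in \cite{BCW} is distortion of the Jacobian, an idea that goes back to \cite{Kopell}. For $r>1$ we use instead the oscillation of order $r$ at a small scale $\rho$, measured by a finite difference. Up to a small error, this measurement is an additive cocycle. So if $gf=fg$, then the total oscillations of $f$ along an orbit segment and along its $g$-image differ only by two boundary terms, which are controlled by the $C^{r}$ norm of $g$.

The $i$th term in the sum has natural size $|\xi_{i}|^{1-r}$, where $\xi_{i}$ is the orbit of a covector. Invariance of the Liouville measure gives, on almost every orbit, a segment of bounded length where the sum of these sizes is much larger than the boundary terms.

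It remains to prevent the terms from cancelling. A perturbation adapted to one orbit segment is not enough for Theorem \ref{Thm:Open}, because an arbitrarily small further perturbation moves the segment away from it. It is also of no use for Theorem \ref{Thm:B}, where the perturbation may not depend on $f$. We therefore cover $M$ with independent random bumps of size $\rho$. At this scale an orbit segment can be positioned in only polynomially many ways, while the probability that the bumps fail to line up near a given position is super-polynomially small. So a single perturbation works for all segments of all nearby maps, and against all $g$.

\subsubsection{Structure of paper}

Section \ref{Sec:Background} fixes notation and collects the properties of finite differences that we need. In Section \ref{Sec:Rough} we construct the random perturbation, and in Section \ref{Sec:Centralizer} we show how it constrains commuting maps. Theorems \ref{Thm:Open} and \ref{Thm:Integer} are proved in Section \ref{Sec:Generic}, and Theorem \ref{Thm:B} in Section \ref{Sec:Random}. Appendix \ref{Sec:Periodic} contains the proofs of two standard facts about periodic points.

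\section{Definitions and background}\label{Sec:Background}

Fix $1<r<\infty$. We write
\[
r=k+\alpha,\quad k\in\mathbb{N},\quad 0<\alpha\leq1,\qquad m=k+1,\qquad\theta=\min(1,r-1).
\]

\subsection{Spaces of maps}

For $u:\R^{N}\to\R^{N}$ let
\[
[u]=\sup_{x\neq y}\frac{|D^{k}u(x)-D^{k}u(y)|}{|x-y|^{\alpha}},\qquad\norm{u}=\max_{0\leq j\leq k}\sup|D^{j}u|+[u].
\]
Let $C^{k,\alpha}$ be the space of maps with $\norm{u}<\infty$. For non-integer $r$ this is the space $C^{r}$. For integer $r$ it contains $C^{r}$ as a closed subspace, on which $\norm{\cdot}$ is equivalent to the usual norm.

Let $U$ be the open $\tau$-neighbourhood of $M$. We take $\tau$ so small that the nearest point projection $\Pi$ is smooth on the $2\tau$-neighbourhood and satisfies there
\begin{equation}\label{Eq:Projection}
|(D_{y}\Pi)^{T}\eta|\geq|\eta|/2,\qquad\eta\in T_{\Pi y}M.
\end{equation}
We extend $\Pi$ to a smooth compactly supported map of $\R^{N}$. Fix a smooth function $\chi$, equal to $1$ on $U$ and supported in the $2\tau$-neighbourhood. We extend any $h:M\to\R^{N}$ to $\R^{N}$ by $\bar h=\chi\cdot(h\circ\Pi)$.

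For $K\geq1$, let $\cG_{K}$ be the set of diffeomorphisms $g$ of $M$ such that the extensions of $g$ and $g^{-1}$ have norm at most $K$. Let $\cW\subset C^{k,\alpha}$ be the open set of maps $w$ such that $w(M)\subset U$ and
\[
f_{w}:=\Pi\circ w|_{M}
\]
is a diffeomorphism. Note that $f_{\bar f}=f$. Let $\cW_{K}$ consist of those $w\in\cW$ with $\norm{w}\leq K$, $f_{w}\in\cG_{K}$, and $w(M)$ within distance $(1-1/K)\tau$ of $M$. The sets $\cW_{K}$ increase to $\cW$. By the Arzel\`a--Ascoli theorem, $\cG_{K}$ is compact in the $C^{1}$ topology, and $\cW_{K}$ is compact for locally uniform convergence. We write ${\rm d}$ for the $C^{0}$ distance between maps of $M$.

\begin{lemma}\label{L:Open}
The map $w\mapsto f_{w}$ is continuous. If $w\in\cW$ and $f'$ is $C^{k,\alpha}$-close to $f_{w}$, then $f'=f_{w'}$ for some $w'\in\cW$ close to $w$.
\end{lemma}
\begin{proof}
Composition on the left with a smooth map is continuous in $C^{k,\alpha}$, which gives the first statement. Let $P_{y}^{\perp}$ be the orthogonal projection onto the normal space at $y\in M$. The map $e=f'+P_{f'}^{\perp}(w-f_{w})-w$, defined on $M$, depends continuously on $f'$ and vanishes when $f'=f_{w}$. Take $w'=w+\bar e$.
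\end{proof}

\subsection{Finite differences}

For $a,b\in\R^{N}$ and $0<\rho\leq1$ we define
\[
\Delta_{a}u(z)=u(z+a)-u(z),\qquad\square_{a,b}=\Delta_{a}^{m}\Delta_{b}^{m},\qquad S_{\rho}u(x;a,b)=\rho^{-r}\,\square_{\rho a,\rho b}u(x).
\]
The operator $\square_{a,b}$ annihilates polynomials of degree less than $2m$. Since $\Delta_{a}^{k}u$ is an average of translates of $D^{k}u(a,\dots,a)$, we have $|\Delta_{a}^{m}u|\leq[u]|a|^{r}$. Therefore
\begin{equation}\label{Eq:Basic}
|S_{\rho}u(x;a,b)|\leq2^{m}[u]\min(|a|,|b|)^{r}.
\end{equation}
If $u$ is smooth with compact support and $a,b$ are bounded, then $S_{\rho}u=O(\rho^{2m-r})=O(\rho)$.

\begin{lemma}\label{L:Calculus}
Let $\norm{u},\norm{v}$ and $|a|,|b|,|a'|,|b'|$ be at most $R$. The following hold, with constants depending only on $R,r,N$.
\begin{enumerate}[label=(\roman*)]
\item If $|x-x'|\leq\rho$ then
\[
S_{\rho}u(x;a,b)-S_{\rho}u(x';a',b')=O\big(|x-x'|/\rho+|a-a'|+|b-b'|\big).
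\]
\item With $y=u(x)$ and $B=D_{x}u$,
\[
S_{\rho}(v\circ u)(x;a,b)=D_{y}v\,S_{\rho}u(x;a,b)+S_{\rho}v(y;Ba,Bb)+O(\rho^{\theta}).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $u(x+\rho z)=y+P_{u}(\rho z)+\rho^{r}\hat u(z)$, where $y+P_{u}$ is the Taylor polynomial of degree $k$ at $x$. The $k$-jet of $\hat u$ at $0$ vanishes and $[\hat u]\leq R$. Since $k\geq 1$, it follows that $\hat u$ is uniformly bounded and uniformly Lipschitz on bounded sets. Part (i) follows from the identity $S_{\rho}u(x';a',b')=\square_{a',b'}\hat u((x'-x)/\rho)$.

For (ii), write similarly $v(y+\rho z)=v(y)+P_{v}(\rho z)+\rho^{r}\hat v(z)$. For bounded $z$ we have $u(x+\rho z)=y+\rho(Bz+O(\rho^{\theta}))$. Hence
\[
v(u(x+\rho z))=v(y)+P_{v}(P_{u}(\rho z))+\rho^{r}D_{y}v\,\hat u(z)+\rho^{r}\hat v(Bz)+O(\rho^{r+\theta}).
\]
Now apply $\rho^{-r}\square_{a,b}$ at $z=0$. The polynomial term contributes $O(\rho^{2m-r})=O(\rho)$.
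\end{proof}

A \emph{probe} is a triple $p=(a,b,\zeta)$ of vectors in $\R^{N}$. We define the value of a probe on a map, and its weight, by
\[
T_{\rho}u(x,p)=\langle\zeta,S_{\rho}u(x;a,b)\rangle,\qquad\omega(p)=\sup\{\langle\zeta,\square_{a,b}v(0)\rangle:[v]\leq1\}.
\]
The seminorm $[\,\cdot\,]$ is unchanged when $u$ is replaced by $z\mapsto\rho^{-r}u(x+\rho z)$. So
\begin{equation}\label{Eq:Weight}
|T_{\rho}u(x,p)|\leq[u]\,\omega(p).
\end{equation}
In the definition of $\omega$ we may assume that the $k$-jet of $v$ at $0$ vanishes. It follows that $\omega$ is Lipschitz on bounded sets.

\begin{lemma}\label{L:Weight}
If $\xi\in\R^{N}$ satisfies $\langle\xi,a\rangle=\langle\xi,b\rangle=1$, then $\omega(a,b,\zeta)\geq\frac12|\zeta||\xi|^{-r}$.
\end{lemma}
\begin{proof}
We may assume that $|\zeta|=1$. The map $v(z)=\frac12(\pi|\xi|)^{-r}\cos(\pi\langle\xi,z\rangle)\zeta$ satisfies $[v]\leq1$ and $\Delta_{a}v=\Delta_{b}v=-2v$. So $\square_{a,b}v(0)=4^{m}v(0)$, and the lemma follows since $4^{m}\geq\pi^{r}$.
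\end{proof}

\subsection{Periodic points}

The next two lemmas are proved in Appendix \ref{Sec:Periodic}.

\begin{lemma}\label{L:Gluing}
Let $f,g$ be $C^{1}$ diffeomorphisms of $M$ with $f$ non-degenerate. Suppose that $gx\in\{f^{l}x:|l|\leq L\}$ for almost every non-periodic point $x$ of $f$. Then $g=f^{l}$ for some $|l|\leq L$.
\end{lemma}

\begin{lemma}\label{L:Sard}
For any $\delta>0$ there is a random $C^{r}$ map $X:\R^{N}\to\R^{N}$, with compactly supported law and $\norm{X}\leq\delta$, such that the following holds. For every $u\in C^{k,\alpha}$, almost surely, if $u+X\in\cW$ then $f_{u+X}$ has at most countably many periodic points. Moreover, a generic $f\in\Diff^{r}(M)$ has at most countably many periodic points.
\end{lemma}

\section{Existence of rough maps}\label{Sec:Rough}

The following definition makes no reference to dynamics. In the application, the points $x_{i}$ will run through two orbit segments, and the vectors $c_{i}$ will describe how these points move when the initial point moves.

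\begin{definition}
Let $Q\geq1$. A \emph{$Q$-configuration} is a list $(x_{i},c_{i},p_{i})_{i=1}^{n}$, $n\leq Q$, of points $x_{i}\in M$, vectors $c_{i}\in\R^{N}$ and probes $p_{i}=(a_{i},b_{i},\zeta_{i})$ such that
\[
|x_{i}-x_{i'}|\geq1/Q\ \ (i\neq i'),\qquad1/Q\leq|c_{i}|\leq Q,\qquad|a_{i}|,|b_{i}|\leq1,\qquad|\zeta_{i}|\leq Q.
\]
A map $w\in C^{k,\alpha}$ is \emph{$(\delta,Q)$-rough at scale $\rho$} if for every $Q$-configuration there is $t\in[0,(\log\rho)^{2}]$ with
\begin{equation}\label{Eq:Rough}
\Big|\sum_{i}T_{\rho}w(x_{i}+t\rho c_{i},p_{i})\Big|\geq\delta\sum_{i}\omega(p_{i})-\frac1Q.
\end{equation}
\end{definition}

\begin{remark}\label{R:Stable}
By \eqref{Eq:Weight}, if $w$ is $(\delta,Q)$-rough at scale $\rho$ and $[w'-w]\leq\delta/2$, then $w'$ is $(\delta/2,Q)$-rough at scale $\rho$. The allowed size of $w'-w$ depends on neither $Q$ nor $\rho$.
\end{remark}

In this section we prove the following.

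\begin{claim}\label{Claim:Rough}
There is $C_{0}=C_{0}(r,N)$ with the following property. For any $\delta,\eta\in(0,1]$ and $Q\geq1$ there are $\rho<\eta$ and a random smooth compactly supported map $V:\R^{N}\to\R^{N}$, taking finitely many values, such that
\begin{enumerate}[label=(\roman*)]
\item $[V]\leq C_{0}\delta$ and $\norm{V}_{C^{k}}\leq\eta$,
\item for every $u$ with $\norm{u}\leq Q$, the map $u+V$ is $(\delta,Q)$-rough at scale $\rho$ with probability at least $1-\eta$.
\end{enumerate}
\end{claim}

Put $R=\sqrt N+2m+1$. Let $\mathcal{B}$ be the set of smooth maps $\phi:\R^{N}\to\R^{N}$ supported in the ball $B(0,R)$ with $\norm{\phi}\leq1$.

\begin{lemma}\label{L:Profiles}
There is $c_{0}=c_{0}(r,N)>0$ with the following property. For any $Q$ and $\varepsilon>0$ there is a finite set $\mathcal{P}=-\mathcal{P}\subset\mathcal{B}$ such that
\[
\max_{\phi\in\mathcal{P}}\langle\zeta,\square_{a,b}\phi(y)\rangle\geq c_{0}\,\omega(a,b,\zeta)-\varepsilon
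\]
whenever $|y|\leq\sqrt N$, $|a|,|b|\leq1$ and $|\zeta|\leq Q$.
\end{lemma}
\begin{proof}
The quantity $\square_{a,b}\phi(y)$ only involves values of $\phi$ on the closed ball of radius $R-1$. Given $v$ with $[v]\leq1$, subtract from $v(\cdot-y)$ its Taylor polynomial of degree $k$ at $0$. Multiply the result by a fixed smooth function that equals $1$ on this ball and is supported in $B(0,R-\frac12)$. We obtain a map $\phi$ with $\square_{a,b}\phi(y)=\square_{a,b}v(0)$ and $\norm{\phi}\leq1/c_{0}$, for a suitable $c_{0}$. Mollifying $c_{0}\phi$ shows that the supremum of $\langle\zeta,\square_{a,b}\phi(y)\rangle$ over $\mathcal{B}$ is at least $c_{0}\,\omega(a,b,\zeta)$. Since $\mathcal{B}$ is totally bounded in $C^{0}$, we can take $\mathcal{P}$ to be a sufficiently fine symmetric net.
\end{proof}

\begin{proof}[Proof of Claim \ref{Claim:Rough}]
Take $\mathcal{P}$ from Lemma \ref{L:Profiles} with $\varepsilon=c_{0}/(2Q^{2})$. For small $\rho$ define
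\[
V(x)=\frac{\delta}{c_{0}}\,\rho^{r}\sum_{\nu}\phi_{\nu}(x/\rho-\nu).
\]
The sum runs over those $\nu\in\Z^{N}$ for which $\rho\nu$ is within distance $1$ of $M$, and the $\phi_{\nu}$ are independent and uniformly distributed in $\mathcal{P}$. The supports of the summands have bounded overlap. So $[V]\leq C_{0}\delta$ and $\norm{V}_{C^{k}}\leq C_{0}\delta\rho^{\alpha}$, which gives (i) for small $\rho$. We prove (ii) in three steps. The smallness required of $\rho$ will not depend on $u$.

\emph{One configuration and one value of $t$.} Put $y_{i}=x_{i}/\rho+tc_{i}$ and
\[
\Sigma_{t}=\sum_{i}T_{\rho}(u+V)(\rho y_{i},p_{i}).
\]
The $i$th term only depends on those $\phi_{\nu}$ with $|\nu-y_{i}|\leq2R$. Let $\nu_{i}$ be a lattice point nearest to $y_{i}$. For small $\rho$ the points $y_{i}$ are far apart, so $\phi_{\nu_{i}}$ only enters the $i$th term. Choose $\phi_{i}^{*}\in\mathcal{P}$ realizing the maximum in Lemma \ref{L:Profiles} for the point $y_{i}-\nu_{i}$ and the probe $p_{i}$.

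Condition on all $\phi_{\nu}$ other than the $\phi_{\nu_{i}}$. The choice $\phi_{\nu_{i}}=\phi_{i}^{*}$ for all $i$ gives $\Sigma_{t}=\Sigma'+\Sigma''$, and the choice $\phi_{\nu_{i}}=-\phi_{i}^{*}$ for all $i$ gives $\Sigma_{t}=\Sigma'-\Sigma''$. Here $\Sigma'$ is determined by the conditioning, and $\Sigma''\geq\delta\sum_{i}\omega(p_{i})-1/(2Q)$. For at least one of the two choices we have $|\Sigma_{t}|\geq\Sigma''$. Hence
\begin{equation}\label{Eq:OneTime}
|\Sigma_{t}|\geq\delta\sum_{i}\omega(p_{i})-\frac{1}{2Q}
\end{equation}
with probability at least $\kappa:=|\mathcal{P}|^{-Q}$.

\emph{One configuration.} Let $t$ run through the multiples of $5RQ$ in $[0,(\log\rho)^{2}]$. For a fixed $i$, the corresponding points $y_{i}$ are at least $5R$ apart. For different $i$ they are at least $1/(Q\rho)-2Q(\log\rho)^{2}$ apart. So for small $\rho$ the variables $\Sigma_{t}$ depend on disjoint sets of $\phi_{\nu}$, and are independent. The probability that \eqref{Eq:OneTime} fails for all these $t$ is at most
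\[
\exp\big(-\kappa(\log\rho)^{2}/(5RQ)\big).
\]

\emph{All configurations.} The $Q$-configurations form a bounded subset of a finite union of Euclidean spaces. So they contain a $\rho^{2}$-dense subset with at most $\rho^{-C}$ elements, where $C=C(Q,M)$. Since $\kappa$ does not depend on $\rho$, for small $\rho$ the following has probability at least $1-\eta$: every configuration in this subset satisfies \eqref{Eq:OneTime} for some $t$. By Lemma \ref{L:Calculus}(i) and the Lipschitz property of $\omega$, changing a configuration by $\rho^{2}$ changes both sides of \eqref{Eq:OneTime} by $O(\rho)$, uniformly in $t$ and $u$. So for small $\rho$, every $Q$-configuration satisfies \eqref{Eq:Rough} for some $t$.
\end{proof}

\section{Elements in the centralizer of a rough map}\label{Sec:Centralizer}

All our theorems rest on the following statement.

\begin{claim}\label{Claim:Centralizer}
For any $K\geq1$ and $\delta\in(0,1]$ there is $L=L(K,\delta)$ with the following property. Let $w_{j}\in\cW_{K}$ be $(\delta,Q_{j})$-rough at scale $\rho_{j}$, where $Q_{j}\to\infty$ and $\rho_{j}\to0$. Let $g_{j}\in\cG_{K}$ commute with $f_{j}=f_{w_{j}}$. Assume that $f_{j}\to f$ and $g_{j}\to g$ uniformly, and that $f$ is non-degenerate. Then $g=f^{l}$ for some $|l|\leq L$.
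\end{claim}

\subsection{Orbit segments with large total weight}

We identify $T^{*}M$ with $TM$ using the Euclidean metric. A diffeomorphism $h$ acts on covectors $\xi\in T_{x}M$ by $h_{\#}\xi=((D_{x}h)^{-1})^{T}\xi$. Given $f$ and $\xi\neq0$, we write $\xi_{i}=(f^{i})_{\#}\xi$.

\begin{definition}
Let $A\geq1$. A point $x$ has an \emph{$A$-window of length $n$} for $f$ if some non-zero $\xi\in T_{x}M$ satisfies
\begin{equation}\label{Eq:Window}
\sum_{i=0}^{n-1}|\xi_{i}|^{1-r}\geq A\big(|\xi_{0}|^{1-r}+|\xi_{n}|^{1-r}\big).
\end{equation}
\end{definition}

The first half of the next proof is a convexity argument of a kind familiar from the theory of quasi-hyperbolic cocycles, compare \cite{Mane}.

\begin{lemma}\label{L:Window}
For every $A\geq1$ there is $L$ such that, for any $C^{1}$ diffeomorphism $f$, the orbit of almost every point contains a point with an $A$-window of length at most $L$.
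\end{lemma}
\begin{proof}
Choose $\ell$ with $(1+1/A)^{\ell-1}\geq4A$, and put $L=2\ell$. Let $E$ be the set of non-zero covectors $\xi$ such that no covector in the orbit of $\xi$ satisfies \eqref{Eq:Window} with $n\leq L$. By Fubini's theorem, it suffices to show that $E$ has zero Liouville measure.

Let $\xi\in E$ and put $\lambda_{i}=|\xi_{i}|^{1-r}$. Fix $j\in\Z$ and let $s_{i}=\sum_{|l-j|<i}\lambda_{l}$. For $1\leq i\leq\ell$ we have $s_{i}<A(\lambda_{j-i}+\lambda_{j+i})$, so
\[
s_{i+1}=s_{i}+\lambda_{j-i}+\lambda_{j+i}>(1+1/A)s_{i}.
\]
Since $s_{1}=\lambda_{j}$, we obtain
\[
\lambda_{j-\ell}+\lambda_{j+\ell}>s_{\ell}/A\geq4\lambda_{j},\qquad j\in\Z.
\]
Taking $j=0$, we find a sign $\sigma$ with $\lambda_{\sigma\ell}\geq2\lambda_{0}$. By induction, $\lambda_{\sigma(i+1)\ell}\geq2\lambda_{\sigma i\ell}$ for all $i\geq0$. That is,
\begin{equation}\label{Eq:Decay}
|\xi_{\sigma i\ell}|\leq2^{-i/(r-1)}|\xi|,\qquad i\geq0.
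\end{equation}
The map $f_{\#}$ preserves the Liouville measure, because its determinant on the fibre over $x$ is the inverse of the Jacobian of $f$ at $x$. For a fixed $\sigma$, the covectors with $|\xi|\leq1$ that satisfy \eqref{Eq:Decay} are mapped by iterates of $f_{\#}$ into disc bundles of arbitrarily small measure. So they form a null set. Since $E$ is invariant under scaling, it is null.
\end{proof}

\subsection{An approximate cocycle}

A \emph{frame} is a tuple $q=(x,a,b,\xi)$ with $x\in M$ and $a,b,\xi\in T_{x}M$. For a diffeomorphism $h$ we define
\[
hq=(hx,\,D_{x}h\,a,\,D_{x}h\,b,\,h_{\#}\xi),\qquad\beta_{\rho}(h,q)=\langle h_{\#}\xi,S_{\rho}\bar h(x;a,b)\rangle.
\]
For $w\in\cW$ we associate to $q$ the probe
\[
p_{w}(q)=(a,b,\zeta),\qquad\zeta=(D_{w(x)}\Pi)^{T}(f_{w})_{\#}\xi.
\]

\begin{lemma}\label{L:Cocycle}
Let $h,h'\in\cG_{K}$ and $w\in\cW_{K}$. Uniformly for $q$ in a bounded set of frames,
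\begin{enumerate}[label=(\roman*)]
\item $\beta_{\rho}(h'h,q)=\beta_{\rho}(h,q)+\beta_{\rho}(h',hq)+O(\rho^{\theta})$,
\item $|\beta_{\rho}(h,q)|\leq2^{m}K^{2}|\xi|\min(|a|,|b|)^{r}$,
\item $\beta_{\rho}(f_{w},q)=T_{\rho}w(x,p_{w}(q))+O(\rho^{\theta})$,
\item if $\langle\xi,a\rangle=\langle\xi,b\rangle=1$ then $\omega(p_{w}(q))\geq|\xi|^{1-r}/(4K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $U$, the extension of $h'h$ is the composition of the extensions of $h'$ and $h$. The derivative of the extension of $h'$ at $y=hx$ is $D_{y}h'$ composed with the orthogonal projection onto $T_{y}M$. Its transpose maps $(h'h)_{\#}\xi$ to $h_{\#}\xi$. So (i) follows from Lemma \ref{L:Calculus}(ii).

Part (ii) follows from \eqref{Eq:Basic} and $|h_{\#}\xi|\leq K|\xi|$.

For (iii), note that the extension of $f_{w}$ equals $\Pi\circ w\circ\Pi$ on $U$. Apply Lemma \ref{L:Calculus}(ii) twice, using that $S_{\rho}\Pi=O(\rho)$ and that $D_{x}\Pi$ fixes $a$ and $b$.

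Finally, \eqref{Eq:Projection} gives $|\zeta|\geq|\xi|/(2K)$, so (iv) follows from Lemma \ref{L:Weight}.
\end{proof}

\begin{proof}[Proof of Claim \ref{Claim:Centralizer}]
Put $A=2^{m+3}K^{3}/\delta$ and let $L$ be given by Lemma \ref{L:Window}. By compactness of $\cG_{K}$, the convergences $f_{j}\to f$ and $g_{j}\to g$ hold in $C^{1}$. Also, $f$ and $g$ commute.

We will show that if a non-periodic point $x$ has an $A$-window of length $n\leq L$ for $f$, then $gx=f^{l}x$ for some $|l|<n$. The relation $gx=f^{l}x$ passes to the whole orbit of $x$. So the claim will follow from Lemmas \ref{L:Window} and \ref{L:Gluing}.

Assume for a contradiction that $gx\neq f^{l}x$ for all $|l|<n$. Then the $2n$ points $f^{i}x$ and $f^{i}gx$, $0\leq i<n$, are distinct. Let $\xi$ satisfy \eqref{Eq:Window}, and define a frame $q=(x,a,b,\xi)$ by
\[
a=\frac{\xi_{0}}{|\xi_{0}|^{2}},\qquad D_{x}f^{n}\,b=\frac{\xi_{n}}{|\xi_{n}|^{2}}.
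\]
Then $\langle\xi,a\rangle=\langle\xi,b\rangle=1$, and these pairings are preserved by the action of any diffeomorphism. After multiplying $\xi$ by a large constant, we may assume that the images of $a$ and $b$ under all $f^{i}$ and $f^{i}g$, $0\leq i<n$, have length less than $1$. Fix a unit vector $c\in T_{x}M$.

\emph{Choosing a nearby frame.} Let $h$ run through the $2n$ maps $f_{j}^{i}$ and $f_{j}^{i}g_{j}$, $0\leq i<n$. Put $\epsilon_{h}=1$ on the first family and $\epsilon_{h}=-1$ on the second. Consider the points $hx$, the vectors $D_{x}h\,c$, and the probes $p_{w_{j}}(hq)$ with the last entry multiplied by $\epsilon_{h}$. For large $j$ they form a $Q_{j}$-configuration. So there is $t_{j}\in[0,(\log\rho_{j})^{2}]$ such that
\begin{equation}\label{Eq:Lower}
\Big|\sum_{h}\epsilon_{h}\,T_{\rho_{j}}w_{j}\big(hx+t_{j}\rho_{j}D_{x}h\,c,\;p_{w_{j}}(hq)\big)\Big|\geq\frac{\delta}{4K}\sum_{i=0}^{n-1}|\xi_{i}|^{1-r}-o(1)
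\end{equation}
as $j\to\infty$. Here we bounded the weights of the first family by Lemma \ref{L:Cocycle}(iv) and dropped those of the second.

Let $x_{j}=\Pi(x+t_{j}\rho_{j}c)$, and let $q_{j}$ be the frame at $x_{j}$ obtained by projecting $a,b,\xi$ orthogonally to $T_{x_{j}}M$. The extensions of the maps $h$ have uniformly $\theta$-H\"older derivatives. Therefore
\[
hx_{j}=hx+t_{j}\rho_{j}D_{x}h\,c+O\big((t_{j}\rho_{j})^{1+\theta}\big)=hx+t_{j}\rho_{j}D_{x}h\,c+o(\rho_{j}),
\]
and $p_{w_{j}}(hq_{j})-p_{w_{j}}(hq)\to0$. By Lemmas \ref{L:Calculus}(i) and \ref{L:Cocycle}(iii), the sum on the left of \eqref{Eq:Lower} differs by $o(1)$ from
\[
\Sigma_{j}:=\sum_{i=0}^{n-1}\beta_{\rho_{j}}(f_{j},f_{j}^{i}q_{j})-\sum_{i=0}^{n-1}\beta_{\rho_{j}}(f_{j},f_{j}^{i}g_{j}q_{j}).
\]

\emph{Using commutativity.} The maps $g_{j}f_{j}^{n}$ and $f_{j}^{n}g_{j}$ are equal. Expanding $\beta_{\rho_{j}}(\,\cdot\,,q_{j})$ for both by Lemma \ref{L:Cocycle}(i), we obtain
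\[
\Sigma_{j}=\beta_{\rho_{j}}(g_{j},q_{j})-\beta_{\rho_{j}}(g_{j},f_{j}^{n}q_{j})+o(1).
\]
We have $q_{j}\to q$ and $f_{j}^{n}q_{j}\to f^{n}q$. Moreover $|a|=|\xi_{0}|^{-1}$ and $|D_{x}f^{n}\,b|=|\xi_{n}|^{-1}$. So Lemma \ref{L:Cocycle}(ii) gives
\[
|\Sigma_{j}|\leq2^{m}K^{2}\big(|\xi_{0}|^{1-r}+|\xi_{n}|^{1-r}\big)+o(1).
\]
Comparing with \eqref{Eq:Lower} and letting $j\to\infty$, we find
\[
\sum_{i=0}^{n-1}|\xi_{i}|^{1-r}\leq\frac{2^{m+2}K^{3}}{\delta}\big(|\xi_{0}|^{1-r}+|\xi_{n}|^{1-r}\big)=\frac{A}{2}\big(|\xi_{0}|^{1-r}+|\xi_{n}|^{1-r}\big).
\]
This contradicts \eqref{Eq:Window}.
\end{proof}

\section{Centralizers of generic diffeomorphisms}\label{Sec:Generic}

\subsection{Non-integer regularity}

When $\alpha<1$, perturbations at widely separated scales can be added without increasing the norm much. This lets us keep $\delta$ fixed along infinitely many scales.

\begin{lemma}\label{L:AllScales}
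Let $\alpha<1$, $u\in C^{k,\alpha}$ and $\delta\in(0,1]$. There are $w$ with $\norm{w-u}\leq(C_{0}+2)\delta$, and sequences $Q_{j}'\to\infty$ and $\rho_{j}\to0$, such that $w$ is $(\delta,Q_{j}')$-rough at scale $\rho_{j}$ for every $j$.
\end{lemma}
\begin{proof}
Put $w_{0}=u$ and $\sigma_{0}=1$. We choose inductively $Q_{j}\geq\max(2j,\norm{w_{j-1}})$, a scale $\rho_{j}<1/j$, a smooth compactly supported map $V_{j}$, and $0<\sigma_{j}<\sigma_{j-1}/2$, such that
\begin{enumerate}[label=(\alph*)]
\item $w_{j}=w_{j-1}+V_{j}$ is $(\delta,Q_{j})$-rough at scale $\rho_{j}$, and $[V_{j}]\leq C_{0}\delta$,
\item $\norm{V_{j}}_{C^{k}}\leq2^{-j-1}\delta\sigma_{j-1}^{\alpha}$, and $\norm{V_{j}}_{C^{0}}\leq2^{-j}4^{-m}Q_{i}^{-3}\rho_{i}^{r}$ for $1\leq i<j$,
\item $|D^{k}V_{j}(x)-D^{k}V_{j}(y)|\leq2^{-j}\delta|x-y|^{\alpha}$ whenever $|x-y|\leq\sigma_{j}$.
\end{enumerate}
Conditions (a) and (b) are provided by Claim \ref{Claim:Rough}. Condition (c) then holds for small $\sigma_{j}$, because $V_{j}$ is smooth and $\alpha<1$.

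Let $w=u+\sum_{j}V_{j}$. By (b), the series converges in $C^{k}$ and $\norm{w-u}_{C^{k}}\leq\delta$. Also by (b), the inequality in (c) holds when $|x-y|\geq\sigma_{j-1}$. So for given $x$ and $y$ it holds for all $j$ with at most one exception. Hence $[w-u]\leq(C_{0}+1)\delta$.

By the second bound in (b), the tail $\sum_{j>i}V_{j}$ changes the left side of \eqref{Eq:Rough} at scale $\rho_{i}$ by at most $1/Q_{i}$, for any $Q_{i}$-configuration. So we can take $Q_{i}'=Q_{i}/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Open}]
Let $f\in\Diff^{r}(M)$, and apply Lemma \ref{L:AllScales} with $u=\bar f$ and $\delta$ small. Then $w\in\cW$, and $f_{w}$ is as close to $f$ as we wish. By Lemma \ref{L:Open} and Remark \ref{R:Stable}, $f_{w}$ has an open neighbourhood in which every diffeomorphism has the form $f'=f_{w'}$, where $w'\in\cW$ is $(\delta/2,Q_{j}')$-rough at scale $\rho_{j}$ for every $j$.

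Let such an $f'$ be non-degenerate, and let $g\in Z^{r}(f')$. Choose $K$ with $w'\in\cW_{K}$ and $g\in\cG_{K}$. Claim \ref{Claim:Centralizer}, applied to the constant sequences $w'$ and $g$, shows that $g\in\langle f'\rangle$. We take $\mathcal{O}$ to be the union of these neighbourhoods over all $f$ and all small $\delta$.
\end{proof}

\subsection{Integer regularity}

\begin{proof}[Proof of Theorem \ref{Thm:Integer}]
Let $\mathcal{V}(K,\varepsilon)$ be the set of $f\in\Diff^{r}(M)$ such that every $g\in\cG_{K}$ commuting with $f$ is at $C^{1}$ distance less than $\varepsilon$ from some iterate of $f$. This set is open, since $\cG_{K}$ is $C^{1}$-compact and commutation is a closed condition.

We show that it is dense. By Lemma \ref{L:Sard}, it suffices to approximate a non-degenerate $f$. Fix a small $\delta$. For large $j$, Claim \ref{Claim:Rough} gives a smooth $V_{j}$ with $[V_{j}]\leq C_{0}\delta$ and $\norm{V_{j}}_{C^{k}}\leq1/j$, such that $w_{j}=\bar f+V_{j}$ is $(\delta,j)$-rough at a scale $\rho_{j}<1/j$. For large $j$ the maps $w_{j}$ lie in a fixed $\cW_{K'}$ with $K'\geq K$. The diffeomorphisms $f_{j}=f_{w_{j}}$ converge to $f$ in $C^{1}$, and they lie in any prescribed $C^{r}$ neighbourhood of $f$ if $\delta$ is small.

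Suppose that $f_{j}\notin\mathcal{V}(K,\varepsilon)$ for infinitely many $j$, and let $g_{j}\in\cG_{K}$ be witnesses. By Claim \ref{Claim:Centralizer}, a subsequence of $g_{j}$ converges in $C^{1}$ to some $f^{l}$. Since $f_{j}^{l}\to f^{l}$ in $C^{1}$ as well, this is a contradiction.

So a generic $f$ lies in $\mathcal{V}(K,1/K)$ for every $K\in\mathbb{N}$. Every $g\in Z^{r}(f)$ is then a $C^{1}$ limit of iterates $f^{l_{i}}$. If $g\notin\langle f\rangle$ we may take the $l_{i}$ distinct, and then $f^{l_{i+1}-l_{i}}\to{\rm id}$ in $C^{1}$.
\end{proof}

\section{Centralizers of random perturbations}\label{Sec:Random}

In this section we prove Theorem \ref{Thm:B}. The amplitudes $\delta$ now have to be summable, so the bound $L(K,\delta)$ grows from one scale to the next. This does no harm, because $L$ is known before the scale is chosen.

Fix $\delta_{0}\in(0,1]$, and let $X$ be the random map from Lemma \ref{L:Sard} with $\norm{X}\leq\delta_{0}$. We define two closed sets of bad maps:
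\begin{itemize}
\item $\mathcal{R}(K,L,\varepsilon)$ is the set of $w\in\cW_{K}$ such that ${\rm d}(f_{w}^{l},f_{w}^{l'})\leq2\varepsilon$ for some distinct $l,l'\in[-L,L]$;
\item $\mathcal{S}(K,L,\varepsilon)$ is the set of $w\in\cW_{K}$ such that some $g\in\cG_{K}$ commutes with $f_{w}$ and satisfies ${\rm d}(g,f_{w}^{l})\geq\varepsilon$ for all $|l|\leq L$.
\end{itemize}

\begin{lemma}\label{L:Separation}
For any $K,L$ and $\eta>0$ there is $\varepsilon>0$ such that
\[
\mathbb{P}\big(u+X\in\mathcal{R}(K,L,\varepsilon)\big)\leq\eta\qquad\text{for every }u\in C^{k,\alpha}.
\]
\end{lemma}
\begin{proof}
Otherwise there are $u_{i}$ such that $u_{i}+X\in\mathcal{R}(K,L,1/i)$ with probability greater than $\eta$. The $u_{i}$ are then bounded in $C^{k,\alpha}$, so we may assume that they converge locally uniformly to some $u\in C^{k,\alpha}$. With probability at least $\eta$, infinitely many of these events occur. In that case $u+X\in\cW_{K}$ and $f_{u+X}$ has finite order. This contradicts Lemma \ref{L:Sard}.
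\end{proof}

\begin{lemma}\label{L:Asymmetry}
Let $K\geq1$, $\delta\in(0,1]$ and $L\geq L(K,\delta)$. For any $\varepsilon,\eta>0$ there is a random smooth map $V$, independent of $X$ and taking finitely many values, such that $\norm{V}\leq(C_{0}+1)\delta$ and
\[
\mathbb{P}\big(u+X+V\in\mathcal{S}(K,L,\varepsilon)\big)\leq\eta\qquad\text{for every }u\in C^{k,\alpha}.
\]
\end{lemma}
\begin{proof}
Let $V^{i}$ and $\rho_{i}$ be given by Claim \ref{Claim:Rough} with parameters $\delta$, $2^{-i}$ and $Q=i$. We realize all $V^{i}$ on one probability space, independently of $X$. For large $i$ we have $\norm{V^{i}}\leq(C_{0}+1)\delta$.

Suppose that no such $V^{i}$ satisfies the conclusion. Then there are $u_{i}$ such that $w_{i}=u_{i}+X+V^{i}$ lies in $\mathcal{S}(K,L,\varepsilon)$ with probability greater than $\eta$. As before the $u_{i}$ are bounded, and we may assume that they converge locally uniformly to some $u\in C^{k,\alpha}$. We now have three facts.
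\begin{itemize}
\item With probability at least $\eta$, we have $w_{i}\in\mathcal{S}(K,L,\varepsilon)$ for infinitely many $i$.
\item Almost surely, $w_{i}$ is $(\delta,i)$-rough at scale $\rho_{i}$ for all large $i$. This follows from Claim \ref{Claim:Rough}, applied conditionally on $X$, and the Borel--Cantelli lemma.
\item Almost surely, if $u+X\in\cW$ then $f_{u+X}$ is non-degenerate.
\end{itemize}
Fix an outcome for which all three hold. Along a subsequence we have $w_{i}\in\mathcal{S}(K,L,\varepsilon)$ and $w_{i}\to u+X\in\cW_{K}$, and the corresponding maps $g_{i}\in\cG_{K}$ converge to some $g$. Then ${\rm d}(g,f_{u+X}^{l})\geq\varepsilon$ for all $|l|\leq L$. This contradicts Claim \ref{Claim:Centralizer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:B}]
We choose the parameters in the following order.
\begin{enumerate}[label=(\arabic*)]
\item Put $\delta_{j}=2^{-j}\delta_{0}$, and take an increasing sequence $L_{j}\geq L(j,\delta_{j})$.
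\item Take $\varepsilon_{j}$, decreasing to $0$, from Lemma \ref{L:Separation} with $K=j$, $L=L_{j+1}$ and $\eta=2^{-j}$.
\item Take $V_{j}$ from Lemma \ref{L:Asymmetry} with $K=j$, $\delta=\delta_{j}$, $L=L_{j}$, $\varepsilon=\varepsilon_{j}$ and $\eta=2^{-j}$. We make $X,V_{1},V_{2},\dots$ independent.
\end{enumerate}
The series $V=X+\sum_{j}V_{j}$ converges in $C^{r}$, uniformly over all outcomes, and $\norm{V}\leq(C_{0}+2)\delta_{0}$. Let $\mu$ be the law of $V|_{M}$. It is compactly supported, and its support is as small as we wish if $\delta_{0}$ is small.

Fix $u\in C^{r}(M,\R^{N})$ and put $w=\bar u+V$. Conditioning on all $V_{i}$, Lemma \ref{L:Separation} gives
\[
\mathbb{P}\big(w\in\mathcal{R}(j,L_{j+1},\varepsilon_{j})\big)\leq2^{-j}.
\]
Conditioning on all $V_{i}$ with $i\neq j$, Lemma \ref{L:Asymmetry} gives
\[
\mathbb{P}\big(w\in\mathcal{S}(j,L_{j},\varepsilon_{j})\big)\leq2^{-j}.
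\]
By the Borel--Cantelli lemma, almost surely $w$ lies in only finitely many of these sets.

Fix such an outcome with $w\in\cW$. Put $f=f_{w}$ and let $g\in Z^{r}(f)$. For all large $j$ we have $w\in\cW_{j}$ and $g\in\cG_{j}$. Since $w\notin\mathcal{S}(j,L_{j},\varepsilon_{j})$, there is $|l_{j}|\leq L_{j}$ with ${\rm d}(g,f^{l_{j}})<\varepsilon_{j}$. Hence ${\rm d}(f^{l_{j}},f^{l_{j+1}})<2\varepsilon_{j}$. Since $w\notin\mathcal{R}(j,L_{j+1},\varepsilon_{j})$, this forces $l_{j+1}=l_{j}$. So $l_{j}$ is eventually equal to a constant $l$, and $g=f^{l}$.
\end{proof}

\appendix

\section{Some properties of periodic points}\label{Sec:Periodic}

\begin{proof}[Proof of Lemma \ref{L:Gluing}]
The periodic points of $f$ form a null set. This is clear in case (a) of the definition of non-degeneracy. In case (b) it holds because $D_{p}f^{n}={\rm id}$ at any density point $p$ of the fixed set of $f^{n}$. So the finitely many closed sets $E_{l}=\{x:gx=f^{l}x\}$, $|l|\leq L$, have a dense union and therefore cover $M$.

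In case (a), the set of non-periodic points is dense, and it is connected because $\dim M\geq2$. The sets $E_{l}$ cut it into finitely many disjoint relatively closed pieces. So one $E_{l}$ contains all of it, and then $E_{l}=M$.

In case (b), let $E_{l}'$ be the closure of the interior of $E_{l}$. These sets still cover $M$. The maps $g$ and $f^{l}$ have the same $1$-jet at every point of $E_{l}'$. If $p\in E_{l}'\cap E_{l'}'$ with $l>l'$, then $f^{l-l'}$ fixes $p$ and has derivative ${\rm id}$ there, which is excluded. So the $E_{l}'$ are disjoint, and by connectedness one of them equals $M$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Sard}]
Call a point $p$ of minimal period $n$ \emph{simple} if $1$ is not an eigenvalue of $D_{p}f^{n}$. Such a point is isolated in the fixed set of $f^{n}$. So if all periodic points are simple, there are at most countably many of them.

Choose smooth compactly supported maps $X_{i}:\R^{N}\to\R^{N}$ with $\sum_{i}\norm{X_{i}}\leq\delta$, whose restrictions to $M$ span a dense subspace of $C^{0}(M,\R^{N})$. Let $X=\sum_{i}t_{i}X_{i}$, where the $t_{i}$ are independent and uniform in $(-1,1)$. Fix $u$, and write $f_{t}=f_{u+X}$ when $u+X\in\cW$.

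Let $p^{0}$ have minimal period $n$ for $f_{t^{0}}$. The span of the $X_{i}$ realizes arbitrary values at the $n$ points of this orbit. So for some $I$, the derivative of $f_{t}^{n}(p)$ with respect to $(t_{1},\dots,t_{I})$ is surjective for $(t,p)$ in a neighbourhood of $(t^{0},p^{0})$. Fix the remaining $t_{i}$. In this neighbourhood, the equation $f_{t}^{n}(p)=p$ defines a $C^{1}$ manifold of dimension $I$. The critical points of its projection to $(t_{1},\dots,t_{I})$ are the solutions where $D_{p}f_{t}^{n}$ has the eigenvalue $1$. By Sard's theorem in equal dimensions and Fubini's theorem, such solutions occur in the neighbourhood only for a null set of $t$. Countably many such neighbourhoods cover all pairs $(t^{0},p^{0})$. Hence almost surely all periodic points of $f_{t}$ are simple.

Taking $u=\bar f$ and $\delta$ small, we see that the diffeomorphisms whose periodic points are all simple are dense in $\Diff^{r}(M)$. They form a $G_{\delta}$ set. Indeed, for each $n$ and $l$ it is a $C^{1}$-open condition that $D_{p}f^{n}$ does not have the eigenvalue $1$ at any $p$ with $f^{n}p=p$ and $|f^{i}p-p|\geq1/l$ for $0<i<n$.
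\end{proof}

\end{document}
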